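\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Braid}{\texttt{(BRAID)}}
\newcommand{\Cave}{\texttt{(CAVE)}}
\newcommand{\ZZ}{\texttt{(Z=Z)}}
\newcommand{\LineCubic}{\texttt{(1-{}-{}-0)}}

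\begin{document}

\title{Reduction of Plane Quartics and torsion Ceresa classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the locus of genus 3 curves with torsion Ceresa class has exactly two components of dimension at least two: the hyperelliptic locus and one surface. We also determine the components of dimension one that do not degenerate to four lines, and we exhibit a new component that does.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus 3, embedded in its Jacobian $J$, and let $C^-$ be its image under inversion. The cycle $C-C^-$ is homologically trivial, so it has an Abel-Jacobi image $\nu(C)$ in the primitive intermediate Jacobian of $J$. This \emph{Ceresa class} does not depend on the embedding. It is torsion when $C$ is hyperelliptic, and Ceresa showed that it has infinite order when $C$ is very general~\cite{Cer83}. The curves for which it is torsion form a countable union $\cT$ of closed subvarieties of the moduli space $M_3$~\cite{BP13}, and it is a natural problem to find its components.

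The first restriction is due to Collino and Pirola. They showed that the infinitesimal invariant of $\nu$ at a plane quartic recovers its equation, and deduced that a family of quartics with trivial Ceresa cycle has at most three moduli~\cite[Cor.~4.3.4]{CP95}. More recently, Gao and Zhang~\cite{GZ24}, Hain~\cite{Hai24}, and Kerr and Tayou~\cite{KT24} proved that the components of $\cT$ of positive dimension are not Zariski dense. Their results do not identify these components.

Examples came late. Beauville found a first quartic in $\cT$~\cite{Bea21}. Laga and Shnidman then found infinitely many one-parameter families of Picard curves whose Ceresa cycle is torsion already in the Chow group, and they asked for the components of this vanishing locus and their dimensions~\cite[Sec.~1.3]{LS24}. Finally, a surface $\cS\subset\cT$ with generic Hodge group is constructed in the recent preprint~\cite{Two26}.

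In this paper we solve the problem in dimension at least two. We prove that the hyperelliptic locus and $\cS$ are the only such components of $\cT$ (see Thm.~\ref{thm:components}). In particular, there is no component of dimension three. We also prove that a component of dimension one is one of the families of Picard curves, unless its closure in $\overline M_3$ contains one specific point, the union of four lines in general position. This exception is needed, since we find a family of quartics in $\cT$ that degenerates to four lines (see Thm.~\ref{thm:ciani}). To our knowledge, this family is new. The results are collected in Tab.~\ref{tab:loci}.

Our starting point is Zhang's formula for the height of the Ceresa cycle over a function field~\cite{Zha10}. In genus 3 it expresses the height as a sum of local terms, which were studied by Yamaki~\cite{Yam10}, Cinkir~\cite{Cin15} and de Jong~\cite{dJ17}. These terms are non-negative except at four lines, and they vanish only for smooth quartics and for certain quartics that contain a line. We then pass from reduction types to invariants, using the dictionary of van Bommel, Docking, Lercier and Lorenzo Garc\'ia~\cite{BDLL24}, in which quartics containing a line satisfy a relation of degree 6. A degree count shows that this relation holds on the whole family. Its differential then separates $\cS$ from the Picard curves.

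\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}clcll@{}}
\toprule
Locus & Curves & Dim. & Degenerations & Torsion class\\
\midrule
$\cH$ & hyperelliptic & 5 & hyperelliptic & classical\\
$\cS$ & $I_3=0$, $\rk\Cat\le4$ & 2 & contain a line & \cite{Two26}\\
$\cP_j$ & $y^3l(x,z)=f(x,z)$, $j(f)=j$ & 1 & line and cubic & some $j$, \cite{LS24}\\
$\cQ$ & Eq.~\eqref{eq:ciani} & 1 & four lines & Thm.~\ref{thm:ciani}\\
\bottomrule
\end{tabular}
\medskip
\caption{Loci on which the Ceresa class is locally constant}
\label{tab:loci}
\end{table}

\subsection*{Structure of the paper}
Sec.~\ref{sec:prelim} gathers what we need on invariants (Sec.~\ref{sec:inv}), stable reduction (Sec.~\ref{sec:stable}) and the height of the Ceresa cycle (Sec.~\ref{sec:height}). The classification is stated in Sec.~\ref{sec:loci}, where it is reduced to a statement on one-parameter families, Thm.~\ref{thm:families}. We prove the latter in Sec.~\ref{sec:proof}. The new component is the subject of Sec.~\ref{sec:ciani}. App.~\ref{app:slopes} contains two computations on graphs, and App.~\ref{app:known} gives short proofs of the known properties of $\cP_j$ and $\cS$ that we use.

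\begin{remark}
We do not classify the isolated points of $\cT$, and we do not know whether $\cQ$ is the only component that degenerates to four lines. Our restrictions apply \emph{a fortiori} to Ceresa cycles that are torsion in the Chow group, but Thm.~\ref{thm:ciani} concerns only the Abel-Jacobi image.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

We work over $\C$ throughout.

\subsection{Invariants}\label{sec:inv}
Write a ternary quartic as $F=\sum\frac{4!}{i!\,j!\,k!}f_{ijk}\,x^iy^jz^k$. Its \emph{catalecticant} $\Cat(F)$ is the symmetric $6\times6$ matrix $(f_{\mu+\mu'})$ indexed by the exponents of the monomials of degree 2. Its kernel is the space of second order operators in $\partial_x,\partial_y,\partial_z$ that annihilate $F$. We put $I_6=\det\Cat(F)$, and we denote by $I_3$ the invariant of degree 3, normalised by
\begin{equation}\label{eq:I3}
I_3\Bigl(\sum_i a_iL_i^4\Bigr)=\sum_{i<j<k}a_ia_ja_k\det(L_i,L_j,L_k)^4
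\end{equation}
for linear forms $L_i$. Finally, we put
\[
R=I_3^2+144\,I_6 .
\]
This is the relation of degree 6 satisfied by quartics containing a line~\cite[Sec.~3.2]{BDLL24}. We also need its first derivatives at such quartics.

\begin{lemma}\label{lem:slice}
The invariant $R$ vanishes on every quartic with a linear factor. Moreover, at
\begin{equation}\label{eq:normalform}
F=z\,(4x^3+4y^3+12n\,xyz+4c_1xz^2+4c_2yz^2+c_0z^3)
\end{equation}
we have
\[
I_3=12n,\qquad
\frac{\partial R}{\partial f_{220}}=144(c_0+4n^3),\qquad
\frac{\partial R}{\partial f_{310}}=384\,nc_1,\qquad
\frac{\partial R}{\partial f_{130}}=384\,nc_2 .
\]
\end{lemma}

\begin{proof}
Add $4\alpha x^3y+6\beta x^2y^2+4\gamma xy^3$ to $F$. In the basis $x^2,y^2,xz,yz,z^2,xy$, the catalecticant becomes
\[
\begin{pmatrix}
0&\beta&1&0&0&\alpha\\
\beta&0&0&1&0&\gamma\\
1&0&0&n&c_1&0\\
0&1&n&0&c_2&0\\
0&0&c_1&c_2&c_0&n\\
\alpha&\gamma&0&0&n&\beta
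\end{pmatrix}.
\]
The monomials of $I_3$ that contribute modulo $(\alpha,\beta,\gamma)^2$ are
\[
12f_{301}f_{031}f_{112}+4f_{310}f_{031}f_{103}+4f_{130}f_{301}f_{013}+12f_{220}f_{112}^2 .
\]
With $\sigma=c_1\alpha+c_2\gamma$, we obtain
\[
I_3\equiv12n+4\sigma+12n^2\beta,\qquad I_6\equiv-n^2+2n\sigma+(c_0+2n^3)\beta,
\]
and hence $R\equiv384\,n\sigma+144(c_0+4n^3)\beta$. This gives the formulas, and shows that $R$ vanishes on~\eqref{eq:normalform}. Any quartic $zG$ with $G(x,y,0)$ separable can be put in this form, by a linear change of $x,y$ followed by translations of $x,y$ by multiples of $z$. The first assertion follows by density.
\end{proof}

\subsection{Stable reduction}\label{sec:stable}
By a \emph{family} we mean a non-isotrivial stable curve $\pi\colon X\to B$ over a smooth connected projective curve, whose generic fibre is a smooth plane quartic. We put
\[
K=\omega_{X/B},\qquad \E=\pi_*K,\qquad \lambda=\det\E,\qquad d=\deg\lambda .
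\]
By Arakelov's theorem, $K$ is ample and $d>0$. We use the same letter $v$ for a point of $B$ and for its valuation, and $t$ for a uniformiser at $v$.

A node of the fibre $X_v$ has \emph{thickness} $m$ if $X$ has local equation $\xi\eta=t^m$ there. The dual graph $\Gamma_v$ of $X_v$ is metrised by the thicknesses. Let $\delta_{1,v}$ be the total length of its bridges and $\delta_{0,v}$ that of its other edges. Let $h_v\ge0$ be the intersection multiplicity of $B$ at $v$ with the hyperelliptic divisor of the stack $\overline{\mathcal M}_3$. The standard relations between divisor classes~\cite{HM98} give
\begin{equation}\label{eq:classes}
9d=\sum_v(h_v+\delta_{0,v}+3\delta_{1,v}),\qquad K^2=12d-\sum_v(\delta_{0,v}+\delta_{1,v}).
\end{equation}

We name reduction types as in~\cite[Sec.~2.3]{BDLL24}. The curves of types \LineCubic, \Cave\ and \Braid\ are nodal plane quartics~\cite[App.~A]{BDLL24}. They consist respectively of a line and a smooth cubic, of two lines and a smooth conic, and of four lines. There is only one curve of type \Braid, and its dual graph is the complete graph on four vertices. The graph of type \ZZ\ is a square with two opposite sides doubled.

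If all fibres are plane quartics, then $X$ embeds in $\PP(\E)$, and by adjunction its equation $F$ is a section of $\Sym^4\E\otimes\lambda^{-1}$. An invariant of degree $3k$ then gives a section of $\lambda^k$. In this case, $\Sym^2\E=\pi_*(K^{\otimes2})$ is the pull-back of the bundle $\Omega^1(\log)$ of differentials on $\overline{\mathcal M}_3$ with logarithmic poles along the boundary.

\subsection{The height of the Ceresa cycle}\label{sec:height}
Over the locus of smooth fibres, the primitive intermediate Jacobians form a local system $V_{\mathbb R}/V_{\mathbb Z}$ of real tori. It thus makes sense to ask whether $\nu$ is \emph{locally constant} on a family. This is the case if $\nu$ is torsion on every smooth fibre, because then a single integer kills it.

De Jong and Shokrieh attach to $\Gamma_v$ a rational number $s(\Gamma_v)$, its \emph{slope}, and prove~\cite[Sec.~1 and Thm.~D]{dJS21} that
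\begin{equation}\label{eq:djs}
24\,c(X/B)=28d-\sum_v\bigl(3\delta_{0,v}+8\delta_{1,v}+s(\Gamma_v)\bigr)=\int_B\omega_{\mathrm{HR}} .
\end{equation}
Here $c(X/B)$ is the height of the Ceresa cycle, the first equality is Zhang's formula, and $\omega_{\mathrm{HR}}$ is the curvature of the Hain-Reed line bundle. This form is semi-positive, and it vanishes identically if and only if $\nu$ is locally constant (see~\cite[Thm.~13.1]{Hai13} and~\cite[Sec.~2]{GZ24}). Multiplying~\eqref{eq:djs} by 9 and using~\eqref{eq:classes}, we get the following criterion.

\begin{proposition}\label{prop:criterion}
Put $\varepsilon_v=28h_v+\delta_{0,v}+12\delta_{1,v}-9s(\Gamma_v)$. Then $\nu$ is locally constant on a family if and only if $c(X/B)=0$, if and only if $\sum_v\varepsilon_v=0$.
\end{proposition}

The slopes that we need can be extracted from~\cite{Yam10,Cin15}. We recompute them in App.~\ref{app:slopes}.

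\begin{lemma}\label{lem:slopes}
The slope is continuous under contraction of edges, and is unchanged when a bridge is contracted.
\begin{enumerate}
\item Let $\Gamma$ be of type \ZZ, with single edges of lengths $a,b$ and double edges of lengths $(e_1,e_1')$, $(e_2,e_2')$. With $r=\sum_ie_ie_i'/(e_i+e_i')$, we have
\[
s(\Gamma)=\frac{4ab+r(a+b)}{a+b+r}.
\]
\item Let $\Gamma$ be of type \Braid, with two disjoint edges of length $p$ and four edges of length $q$. Then
\[
s(\Gamma)=\frac{pq(p+2q)}{(p+q)^2}.
\]
\end{enumerate}
\end{lemma}

\section{Torsion Ceresa classes and special loci of plane quartics}\label{sec:loci}

Let $\cH\subset M_3$ be the hyperelliptic locus. Let $\cS$ be the closure in $M_3$ of the set of smooth quartics with
\[
I_3(F)=0\qquad\text{and}\qquad\rk\Cat(F)\le4 .
\]
For $j\in\C$, let $\cP_j\subset M_3$ be the curve formed by the smooth Picard curves $y^3l(x,z)=f(x,z)$, where $f$ is a binary quartic with $j$-invariant $j$ and $l$ is a varying linear form. The group of order 3 acting on $y$ determines $j$. As automorphism groups are finite, a point of $M_3$ lies on only finitely many $\cP_j$.

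\begin{proposition}\label{prop:known}
The class $\nu$ is locally constant on each $\cP_j$. The locus $\cS$ is an irreducible surface, and it is contained in $\cT$.
\end{proposition}

The statements on $\nu$ are due to~\cite{LS24} and~\cite{Two26} respectively. We give a proof in App.~\ref{app:known}. The values of $j$ with $\cP_j\subset\cT$ correspond to the torsion points of an elliptic curve~\cite[Thm.~C]{LS24}.

\subsection{The classification}
A \emph{component} of $\cT$ is a maximal irreducible closed subvariety of $M_3$ contained in $\cT$.

\begin{theorem}\label{thm:components}
The components of $\cT$ of dimension at least two are exactly $\cH$ and $\cS$. A component of dimension one is one of the curves $\cP_j$, unless its closure in $\overline M_3$ contains the curve of type \Braid.
\end{theorem}

\begin{corollary}
Let $C\colon F=0$ be a smooth plane quartic whose Ceresa cycle is torsion in the Chow group. Then its field of moduli has transcendence degree at most 2 over $\Q$. If this degree is 2, then $I_3(F)=0$ and $\rk\Cat(F)\le4$.
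\end{corollary}

\begin{proof}
By specialisation of rational equivalence, the smallest $\overline\Q$-subvariety of $M_3$ through $C$ lies in $\cT$ (see~\cite[Sec.~2.2]{LS24}). Its dimension is the transcendence degree in question, and Thm.~\ref{thm:components} applies.
\end{proof}

\subsection{One-parameter families}
We deduce Thm.~\ref{thm:components} from a characterisation of the quartics of height zero over a function field.

\begin{theorem}\label{thm:families}
Let $X\to B$ be a family with no fibre of type \Braid. Then $c(X/B)=0$ if and only if its smooth fibres all lie in $\cS$, or all lie in one curve $\cP_j$.
\end{theorem}

\begin{proof}[Proof of Thm.~\ref{thm:components}]
Let $Y\ne\cH,\cS$ be a component of $\cT$ of positive dimension, and let $\overline Y$ be its closure in $\overline M_3$. Since $\cH$ and $\cS$ lie in $\cT$, there is a point $y\in Y\setminus(\cH\cup\cS)$. Consider an irreducible complete curve in $\overline Y$ that passes through $y$ and misses the point \Braid. A finite cover of it is the base of a family of height zero. By Thm.~\ref{thm:families}, the curve is the closure of some $\cP_j$. This settles the case $\dim Y=1$.

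If $\dim Y\ge2$, any other point $y'\in Y$ lies on such a curve. Indeed, it suffices to blow up $y$ and $y'$ in $\overline Y$ and to take the image of a general complete intersection curve. Then $Y$ is covered by the finitely many $\cP_j$ through $y$, which is absurd. Finally, neither of $\cH$ and $\cS$ contains the other, so both are components.
\end{proof}

\section{Proof of Theorem~\ref{thm:families}}\label{sec:proof}

One implication follows from Prop.~\ref{prop:criterion} and Prop.~\ref{prop:known}. For the other, we fix a family with $c(X/B)=0$ and no fibre of type \Braid.

We first determine its singular fibres (Sec.~\ref{sec:types}). We then show that $R$ vanishes on it, and that the differential of $R$ has many zeros (Sec.~\ref{sec:R}). If this differential is zero, the family lies in $\cS$ (Sec.~\ref{sec:zero}). If not, it singles out a line in each fibre of $\PP(\E)$, and this line cuts out the four collinear flexes of a Picard curve (Sec.~\ref{sec:nonzero}). Most steps use the same fact: a section of a line bundle on $B$ with more zeros than its degree is zero.

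\subsection{Reduction types}\label{sec:types}
We say that a fibre is \emph{balanced} if it is of type \LineCubic\ or \Cave, and if each of its lines $\ell$ carries a positive integer $m_\ell$ such that the thickness of every node is the sum of the $m_\ell$ over the lines through it. The inequality in the next statement goes back to Yamaki~\cite{Yam10}. What we need is the case of equality.

\begin{proposition}\label{prop:balanced}
Let $X_v$ be a fibre of any family, not of type \Braid. Then $\varepsilon_v\ge0$, with equality if and only if $X_v$ is a smooth quartic or is balanced.
\end{proposition}

\begin{proof}
There are five trivalent graphs of genus 3. Inspecting them, we see that $\Gamma_v$ with its bridges contracted is a contraction of \ZZ. We use the notation of Lem.~\ref{lem:slopes}(1), allowing zero lengths, with $a\le b$.

We have $\delta_{0,v}\ge a+b+4r$, with equality if and only if $e_i=e_i'$ for $i=1,2$. We also have $h_v\ge a$. Indeed, if $a>0$, the general deformation of $X_v$ that keeps the two nodes of thicknesses $a$ and $b$ consists of two genus 1 curves meeting at two points. Such a curve lies on the hyperelliptic divisor. So the local equation of this divisor belongs to the ideal generated by the smoothing parameters of the two nodes.

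If $a+b+r=0$, the slope is zero and the statement is clear. Otherwise,
\begin{align*}
(a+b+r)\,\varepsilon_v&\ge(a+b+r)(29a+b+4r)-36ab-9r(a+b)\\
&=(b-3a-2r)^2+12ar+20a^2 .
\end{align*}
Hence $\varepsilon_v\ge0$. Equality means that $h_v=\delta_{1,v}=a=0$, that $e_i=e_i'$, and that $b=2r=e_1+e_2$. These are exactly the balanced fibres, of type \LineCubic\ if one of the $e_i$ is zero and of type \Cave\ otherwise.
\end{proof}

By Prop.~\ref{prop:criterion}, every fibre of our family is therefore a smooth quartic or is balanced. Each line passes through three nodes, so~\eqref{eq:classes} becomes
\begin{equation}\label{eq:total}
\sum_\ell m_\ell=3d,\qquad K^2=3d,
\end{equation}
where $\ell$ runs through the lines of all singular fibres. We write $m_v$ for the sum of the $m_\ell$ over the lines of $X_v$.

\subsection{The invariant of degree 6}\label{sec:R}
Let $X_v$ be a singular fibre. On its deformation space, let $q_e$ be the smoothing parameter of the node $e$. For a line $\ell\subset X_v$, let $Z_\ell$ be the smooth subspace on which $q_e=0$ for the three nodes of $\ell$. Over $Z_\ell$ the component $\ell$ persists, so the equation of the universal quartic has a linear factor. Modulo $t^{m_\ell}$, our family is pulled back from $Z_\ell$. Near $v$, we can thus write
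\begin{equation}\label{eq:factor}
F\equiv zG\pmod{t^{m_\ell}},
\end{equation}
where the linear form $z$ lifts the equation of $\ell$.

\begin{lemma}\label{lem:rho}
The section $R$ of $\lambda^2$ is zero on $B$. Its differential defines a section $\rho$ of $\Sym^2\E\otimes\lambda^2$ that vanishes to order at least $m_v$ at every $v$.
\end{lemma}

\begin{proof}
By Lem.~\ref{lem:slice}, $R$ vanishes on each $Z_\ell$. It therefore lies in the monomial ideal $\mathfrak a=\bigcap_{\ell\subset X_v}(q_e:e\in\ell)$. When there are two lines, $\mathfrak a$ is generated by the parameter of their common node and by the products $q_eq_{e'}$ with $e$ on one line and $e'$ on the other. So for both types, every element of $\mathfrak a$ has valuation at least $m_v$ on $B$. As $3d>2d$, we get $R=0$ on $B$.

The pull-back $\rho$ of $dR$ to $B$, as a section of $\Omega^1(\log)\otimes\lambda^2$, is then independent of the local trivialisation of $\lambda$. Since $\mathfrak a$ is generated by monomials in the $q_e$, we have $d\mathfrak a\subset\mathfrak a\,\Omega^1(\log)$, which gives the order of vanishing.
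\end{proof}

\subsection{The case $\rho=0$}\label{sec:zero}

\begin{proposition}
If $\rho=0$, then the smooth fibres lie in $\cS$.
\end{proposition}

\begin{proof}
The hypothesis implies that all partial derivatives of the polynomial $R$ vanish at $F$. Let $\ell$ be a line of a singular fibre. As $\ell$ meets the residual cubic transversally, we can put $zG$ in the form~\eqref{eq:normalform} over $\C[[t]]$. By~\eqref{eq:factor} and Lem.~\ref{lem:slice},
\[
nc_1\equiv nc_2\equiv c_0+4n^3\equiv0,\qquad I_3(F)\equiv12n\pmod{t^{m_\ell}} .
\]
If neither $c_1$ nor $c_2$ were a unit, then $G$ would reduce to $4(x^3+y^3-n^3z^3+3nxyz)$. This is a product of three linear forms, so the fibre would consist of four lines. Hence $n\equiv0$, and $v(I_3)\ge m_\ell$.

A fibre has at most two lines, so $v(I_3)\ge m_v/2$ for all $v$. Since $3d/2>d$, the section $I_3$ of $\lambda$ is zero. From $R=dR=0$ we then get $I_6=dI_6=0$ at $F$. Suppose that $\Cat(F)$ has rank 5, with kernel spanned by the operator $\kappa$. Then $dI_6$ is a non-zero multiple of the linear form $F'\mapsto\kappa^2(F')$ on quartics, which is not zero. So $\rk\Cat(F)\le4$.
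\end{proof}

\subsection{The case $\rho\ne0$}\label{sec:nonzero}

\subsubsection{A distinguished line}

\begin{lemma}\label{lem:N}
If $\rho\ne0$, then $\E$ has a line subbundle $N$ with $\deg N\ge d/2$.
\end{lemma}

\begin{proof}
By Lem.~\ref{lem:rho}, $\rho$ spans a line subbundle $M\subset\Sym^2\E$ of degree at least $3d-2d=d$. Let $N\subset\E$ be the smallest subbundle with $M\subset\Sym^2N$, and let $k$ be its rank. The determinant gives a non-zero map $M^k\to(\det N)^2$, so $\deg N\ge kd/2$. This rules out $k=3$.

If $k=2$, the quotient $Q=\E/N$ has degree at most 0. It defines a section $p$ of $\PP(\E)$, and $F(p)$ is a section of the bundle $Q^4\otimes\lambda^{-1}$ of negative degree. So $p$ lies on $X$ and $K\cdot p=\deg Q\le0$, which contradicts the ampleness of $K$.
\end{proof}

\subsubsection{A lower bound for sections}
For a section $p$ of $X\to B$ and a line $\ell\subset X_v$, with $z$ as in~\eqref{eq:factor}, we put
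\[
u_\ell(p)=\min\bigl(m_\ell,\,v(z(p))\bigr),\qquad u(p)=\sum_\ell u_\ell(p).
\]

\begin{lemma}\label{lem:hodge}
Every section $p$ satisfies
\[
K\cdot p\ \ge\ \frac d6+\frac{u(p)}9 .
\]
If equality holds, then $4p-K$ has N\'eron-Tate height zero, no fibre is of type \Cave, and $p$ passes through no node.
\end{lemma}

\begin{proof}
We work on the minimal resolution of $X$, whose components over $v$ are the integral points of $\Gamma_v$. A function $\phi$ on these points defines a vertical divisor $V_\phi$. Extending $\phi$ linearly, we have $V_\phi\cdot V_\psi=-\int\phi'\psi'$, and the degree of $V_\phi$ on a component is the sum of the outgoing slopes of $\phi$ there. We use the Hodge index theorem in the following form~\cite[Ch.~III]{Lan88}. A $\Q$-divisor of degree 0 on the generic fibre has non-positive square. If the square is zero, then the divisor has degree 0 on every vertical component, and its class has N\'eron-Tate height zero.

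Fix a line $\ell$ and put $m=m_\ell$. At a node of $\ell$, choose a local equation $\xi\eta=t^k$ of $X$ in which $\ell$ is given by $\xi=0$. Then $z$ and $\xi$ agree up to a unit modulo $t^m$. At the other points of $\ell$, the cubic $G$ is a unit. So $u_\ell(p)$ is the value, at the component met by $p$, of the following function $U_\ell$ on $\Gamma_v$. Along each of the three edges at $\ell$, starting from the other endpoint, $U_\ell$ rises from 0 with slope 1 until it reaches $m$, and then stays constant. It is zero elsewhere. Put
\[
D=4p-K,\qquad\phi_\ell=\tfrac43\min\bigl(U_\ell,u_\ell(p)\bigr)-\tfrac13U_\ell .
\]
Since $K$ has degree 1 on $\ell$, we find
\begin{align*}
D\cdot V_{\phi_\ell}&=4u_\ell(p)-\bigl(\tfrac43u_\ell(p)-\tfrac13m\bigr)=\tfrac83u_\ell(p)+\tfrac13m,\\
-V_{\phi_\ell}^2&=3u_\ell(p)+\tfrac13\bigl(m-u_\ell(p)\bigr)=\tfrac83u_\ell(p)+\tfrac13m .
\end{align*}
If $\ell$ and $\ell'$ lie in the same fibre, the edge joining them has length $m_\ell+m_{\ell'}$. The functions $U_\ell$ and $U_{\ell'}$ vary on complementary segments of this edge, which meet at an interior point $w$. Hence $V_{\phi_\ell}\cdot V_{\phi_{\ell'}}=0$.

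We have $p^2=-K\cdot p$, so $D^2=3d-24\,K\cdot p$. With $V=\sum_\ell V_{\phi_\ell}$ and~\eqref{eq:total}, this gives
\[
0\ge(D+V)^2=4d-24\,K\cdot p+\tfrac83u(p),
\]
which is the inequality.

Suppose that equality holds. Then $D$ has height zero, and $D+V$ has degree 0 on every component. At an interior point of an edge, $D$ has degree 0 or 4. At the point $w$ of a fibre of type \Cave, each of the two outgoing slopes is $-1$ or $1/3$, so $V$ has degree $-2$, $-2/3$ or $2/3$ there. Thus there is no such fibre. If $p$ passed through a node of $\ell$, we would have $0<u_\ell(p)<m_\ell$, and $V$ would have degree $-4/3$ at the points where $U_\ell=u_\ell(p)$. This is again impossible.
\end{proof}

\subsubsection{Four disjoint sections}
The subbundle $N$ of Lem.~\ref{lem:N} defines a line $\PP(\E/N)$ in each fibre of $\PP(\E)$. After a finite base change, which preserves all of the above, this line meets the generic fibre in four sections $p_1,\dots,p_4$, repeated according to multiplicity.

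\begin{lemma}\label{lem:four}
We have $\deg N=d/2$, $K\cdot p_i=d/4$ and $u(p_i)=3d/4$. The line $\PP(\E/N)$ meets every fibre transversally at four distinct smooth points. Every singular fibre has one line, and exactly one $p_i$ meets it.
\end{lemma}

\begin{proof}
Let $\Lambda_i$ be the kernel of $\E/N\to p_i^*K$. It has degree $d-\deg N-K\cdot p_i$. The restriction $f$ of $F$ to $\PP(\E/N)$ is a non-zero section of $\Lambda_1\otimes\Lambda_2\otimes\Lambda_3\otimes\Lambda_4\otimes\lambda^{-1}$. If $e=\sum_vv(f)$ is the number of its zeros, then
\begin{equation}\label{eq:upper}
e+\sum_iK\cdot p_i=3d-4\deg N\le d .
\end{equation}
We claim that for every line $\ell\subset X_v$,
\begin{equation}\label{eq:local}
v(f)+\sum_iu_\ell(p_i)\ge m_\ell .
\end{equation}
This is clear if some $u_\ell(p_i)$ equals $m_\ell$. Otherwise, write the restriction of $z$ to $\PP(\E/N)$ as $t^kz'$, with $z'$ non-zero modulo $t$, and let $P$ be the local section on which $z'$ vanishes. By~\eqref{eq:factor},
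\[
m_\ell\le v(f(P))=v(f)+\sum_iv(z'(p_i))\le v(f)+\sum_iu_\ell(p_i).
\]

A fibre has at most two lines, so~\eqref{eq:local} gives $\sum_iu(p_i)\ge3d-2e$. Combining this with~\eqref{eq:upper} and Lem.~\ref{lem:hodge}, we get
\[
d-e\ \ge\ \sum_iK\cdot p_i\ \ge\ \frac{2d}3+\frac{3d-2e}9\ =\ d-\frac{2e}9 .
\]
Hence $e=0$ and all these inequalities are equalities. In particular $\deg N=d/2$, and each $p_i$ satisfies the conclusions of the equality case of Lem.~\ref{lem:hodge}. So $u_\ell(p_i)$ is $m_\ell$ if $p_i$ meets $\ell$, and 0 otherwise. Equality in~\eqref{eq:local} shows that $p_i$ meets $\ell$ for exactly one index $i$.

If $p_i\ne p_j$, the map $\Lambda_i\oplus\Lambda_j\to\E/N$ is injective. It degenerates exactly where the two sections meet, and its cokernel has length
\begin{equation}\label{eq:meet}
K\cdot p_i+K\cdot p_j-\frac d2=\frac{u(p_i)+u(p_j)}9-\frac d6 .
\end{equation}

Suppose that some section is repeated. It meets no line, so at most two of the sections meet lines. We can therefore find $p_i\ne p_j$ such that, in every singular fibre, one is on the line and the other is on the cubic. Then $u(p_i)+u(p_j)=3d$ and~\eqref{eq:meet} is positive, so $p_i$ and $p_j$ meet in a smooth fibre. On the other hand, $p_i-p_j$ has N\'eron-Tate height zero, because $4p_i-K$ and $4p_j-K$ do. A multiple of it is then a constant section of the constant part of the Jacobian~\cite[Ch.~6]{Lan83}. So $p_i-p_j$ is a locally constant section of the Jacobians, viewed as real tori. As it vanishes at one point, it vanishes identically, a contradiction.

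The four sections are thus distinct. The numbers~\eqref{eq:meet} are non-negative and $\sum_iK\cdot p_i=d$, so they are all zero. The sections are therefore disjoint, with $K\cdot p_i=d/4$ and $u(p_i)=3d/4$. Since $e=0$, the binary form $f$ has four distinct roots in every fibre.
\end{proof}

\subsubsection{Picard curves}
We can now finish the proof of Thm.~\ref{thm:families}.

\begin{proposition}
If $\rho\ne0$, then the smooth fibres lie in one curve $\cP_j$.
\end{proposition}

\begin{proof}
The Hessian of $F$, evaluated at $p_i$, is a section of $p_i^*K^{\otimes6}\otimes\lambda^{-1}$, which has degree $d/2$. The Hessian of $zG$ is divisible by $z$. By~\eqref{eq:factor}, this section therefore has at least $u(p_i)=3d/4$ zeros. Hence it vanishes, and $p_i$ is a flex.

The tangent line at $p_i$ is given by a line subbundle $T_i\subset\E$, which maps isomorphically onto $\Lambda_i$ by transversality. For $i\ne j$ we have $\E=N\oplus T_i\oplus T_j$. So the two tangent lines meet along a section $P_{ij}$ of $\PP(\E)$ that is disjoint from $\PP(\E/N)$. The value $F(P_{ij})$ is a section of $N^4\otimes\lambda^{-1}$, which has degree $d$.

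If $p_i$ meets $\ell$, then $z(p_i)\equiv0$ modulo $t^{m_\ell}$ and $G(p_i)$ is a unit. The tangent line at $p_i$ is then $z=0$ modulo $t^{m_\ell}$, so $F(P_{ij})\equiv0$ modulo $t^{m_\ell}$. The same holds for $p_j$. Thus $F(P_{ij})$ has at least $u(p_i)+u(p_j)=3d/2$ zeros, and $P_{ij}$ lies on $X$.

On the generic fibre, the tangent at $p_i$ now cuts out $3p_i+P_{ij}$ for every $j\ne i$. So all the $P_{ij}$ are equal to one point $P$. Choose coordinates in which $P=(0:1:0)$ and the $p_i$ lie on $y=0$, and write
\[
F=f(x,z)+y\,f_3(x,z)+y^2f_2(x,z)+y^3f_1(x,z).
\]
On each of the four lines given by $f=0$, the form $F$ is a multiple of $y^3$. So $f_3$ and $f_2$ have four distinct roots, and they vanish. The generic fibre is therefore a Picard curve. Finally, the $p_i$ are disjoint sections of a $\PP^1$-bundle over a complete curve, so their cross-ratio is constant.
\end{proof}

\section{A component that degenerates to four lines}\label{sec:ciani}

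Prop.~\ref{prop:balanced} fails for the type \Braid. For the graphs of Lem.~\ref{lem:slopes}(2), we have $h_v=\delta_{1,v}=0$ and $\delta_{0,v}=2p+4q$, so
\begin{equation}\label{eq:braid}
\varepsilon_v=\frac{(p+2q)(2p-q)(p-2q)}{(p+q)^2}.
\end{equation}
This is negative for $p=q$, and zero for $p/q\in\{2,1/2\}$. In this section we give a family whose singular fibres realise exactly these two ratios.

For $\tau\in\C^\times$, consider the Ciani quartic
\begin{equation}\label{eq:ciani}
C_\tau\colon\quad x^4+y^4+z^4+2a\,y^2z^2+2b\,x^2z^2+2c\,x^2y^2=0,
\end{equation}
where $a^2,b^2,c^2$ are the roots of
\[
\Phi(T)=T^3-(2\tau+3)\,T^2+3\,T-(\tau-1)^2
\]
and the signs are chosen so that $abc=\tau-1$. Permuting $a,b,c$ or changing two signs gives an isomorphic curve, so $C_\tau$ depends only on $\tau$.

\begin{theorem}\label{thm:ciani}
For every $\tau\in\C^\times$, the quartic $C_\tau$ is smooth and $\nu(C_\tau)$ is torsion. These curves form a component $\cQ$ of $\cT$ of dimension one, different from all the $\cP_j$.
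\end{theorem}

\begin{proof}
Write the equation as $Q(x^2,y^2,z^2)=0$. The conic $Q=0$ misses the coordinate points. So $C_\tau$ is smooth provided that this conic is smooth and is not tangent to a coordinate line. Both conditions hold, since
\[
\det Q=1+2abc-a^2-b^2-c^2=-4,\qquad(1-a^2)(1-b^2)(1-c^2)=\Phi(1)=-\tau^2 .
\]
We now compute the stable reduction at $\tau=0$ and $\tau=\infty$. Recall that the thickness of a node of a plane model is the valuation of the critical value of its affine equation near that node. We allow rational valuations, since a base change only rescales the graph.

Let $v(\tau)=1$. Up to signs, $(a,b,c)$ reduces to $(-1,-1,-1)$, and the quartic reduces to the four lines $x\pm y\pm z=0$. The two nodes on $x=0$ correspond to disjoint edges of the graph, and both have critical value $1-a^2$. The same holds for $b$ and $c$ on the other coordinate lines. The roots of
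\[
\Phi(1+A)=A^3-2\tau A^2-4\tau A-\tau^2
\]
have valuations $1,\frac12,\frac12$. So the graph is that of Lem.~\ref{lem:slopes}(2), with $(p,q)=(1,\frac12)$.

Let $v(\tau)=-1$. The roots of $\Phi$ have valuations $-\frac12,-\frac12,-1$. We order them so that $v(a)=v(b)=-\frac14$, and then $c^2/2\tau$ reduces to 1. Replacing $x^2$ by $x^2/2b$ and $y^2$ by $y^2/2a$ gives the model
\[
\frac{x^4}{4b^2}+\frac{y^4}{4a^2}+z^4+y^2z^2+x^2z^2+\frac{c^2}{2(\tau-1)}\,x^2y^2=0,
\]
which reduces to the four lines $(x^2+z^2)(y^2+z^2)=0$. The nodes $(1:0:0)$ and $(0:1:0)$ correspond to disjoint edges, and their critical values $1/4b^2$ and $1/4a^2$ have valuation $\frac12$. At the four other nodes, the critical value is a unit times the determinant $-4/(4ab)^2$ of the new conic, which has valuation 1. So $(p,q)=(\frac12,1)$.

A finite cover of the $\tau$-line is therefore the base of a family, and~\eqref{eq:braid} shows that all its terms $\varepsilon_v$ vanish. By Prop.~\ref{prop:criterion}, $\nu$ is locally constant. Its value is thus a point of $V_{\mathbb R}/V_{\mathbb Z}$ fixed by the monodromy.

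The monodromy invariants of $V_\Q$ form a constant Hodge substructure of weight $-1$, which embeds in every limit mixed Hodge structure~\cite{Sch73}. At a fibre of type \Braid\ the Jacobian is totally degenerate, so the limit has only even weights. Hence $V_\Q$ has no non-zero invariants. The monodromy then fixes only a finite subgroup of the torus, and $\nu$ is torsion.

Finally, $I_3(C_\tau)=8(\tau+2)/9$, so $\cQ$ is contained in neither $\cS$ nor $\cH$. By Thm.~\ref{thm:components}, it is a component of $\cT$. It is not one of the $\cP_j$, whose degenerations are of type \LineCubic\ (see App.~\ref{app:known}).
\end{proof}

\appendix

\section{Slopes of two graphs}\label{app:slopes}

Let $\Gamma$ be a metrised stable graph of genus 3. Denote by $r(w,w')$ the effective resistance, and by $K(w)$ the degree of the dualising sheaf on the component $w$. For an edge $e$ with endpoints $e^\pm$ and length $|e|$, put $r_e=r(e^+,e^-)$ and $\Delta_e=r(o,e^+)-r(o,e^-)$, where $o$ is a fixed vertex. By definition, $s(\Gamma)=28\lambda(\Gamma)-3\delta_0-8\delta_1$, where $\lambda(\Gamma)$ is Zhang's invariant. Cinkir's expression for $\lambda(\Gamma)$ in terms of resistances~\cite{Cin11} gives
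\begin{equation}\label{eq:cinkir}
s(\Gamma)=\sum_{\{w,w'\}}K(w)K(w')\,r(w,w')+\sum_e\Bigl(\frac{r_e^2+3\Delta_e^2}{|e|}-2r_e\Bigr)-5\delta_1 .
\end{equation}
The first sum runs over unordered pairs of vertices. The second equals twelve times the tau constant of $\Gamma$ minus its total length, so it vanishes for a circle.

\begin{proof}[Proof of Lem.~\ref{lem:slopes}]
Continuity follows from~\eqref{eq:cinkir}, since $|\Delta_e|\le r_e\le|e|$. A bridge contributes $3|e|+2|e|-5|e|=0$.

(1) Let the double edges join the vertices $1,2$ and $3,4$. Replace them by single edges of lengths $r_i=e_ie_i'/(e_i+e_i')$. This gives a circle of length $L=a+b+r$ with the same resistances between vertices. The terms in $1/|e|$ in~\eqref{eq:cinkir} are unchanged, so
\[
s(\Gamma)=\sum_{\{w,w'\}}r(w,w')-2r(1,2)-2r(3,4).
\]
Two points that cut the circle into arcs of lengths $k$ and $L-k$ have resistance $k(L-k)/L$. Therefore
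\begin{align*}
L\,s(\Gamma)={}&a(b+r)+b(a+r)+(a+r_1)(b+r_2)+(a+r_2)(b+r_1)\\
&-r_1(a+b+r_2)-r_2(a+b+r_1)\ =\ 4ab+r(a+b).
\end{align*}

(2) The resistance is $\alpha=pq/(p+q)$ across an edge of length $p$, and $\beta=q/4+\alpha/2$ across an edge of length $q$. Then~\eqref{eq:cinkir} gives
\[
s(\Gamma)=-2\alpha-4\beta+\frac{5\alpha^2}p+\frac{10\beta^2+6(\alpha-\beta)^2}q=\alpha+\frac{\alpha^2}p=\frac{pq(p+2q)}{(p+q)^2}.\qedhere
\]
\end{proof}

\section{The Picard families and the surface $\cS$}\label{app:known}

\begin{proof}[Proof of Prop.~\ref{prop:known}]
The quartic $y^3l=f$ is singular only when $l$ divides $f$. It is then of type \LineCubic, and the automorphism of order 3 of the family permutes its nodes transitively. So the singular fibres are balanced, and $\nu$ is locally constant on $\cP_j$ by Prop.~\ref{prop:criterion} and Prop.~\ref{prop:balanced}.

Let $\Sigma\subset\C^{15}$ be the set of smooth forms with $I_3=0$ and $\rk\Cat\le4$. Symmetric matrices of corank at least 2 have codimension 3, so every component of $\Sigma$ has dimension at least 11. Each form in $\Sigma$ is annihilated by a pencil of conics in $\partial_x,\partial_y,\partial_z$. We first discard the special pencils.

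Pencils with a fixed line depend on 4 parameters and annihilate a space of quartics of dimension 6, which accounts for dimension at most 10. The other pencils annihilate a space of dimension 4. Those among them with a non-reduced base locus form an irreducible family of dimension 7. They give an irreducible set of forms of dimension at most 11. This set contains the Fermat quartic, which is annihilated by $\partial_x\partial_y$ and $\partial_z(\partial_x+\partial_y)$ and has $I_3\ne0$. So it meets $\Sigma$ in dimension at most 10.

A general form in any component of $\Sigma$ is therefore annihilated by a pencil with four distinct base points. It is then a combination of $L_1^4,\dots,L_4^4$, for linear forms in general position, which we scale so that $\sum L_i=0$. By~\eqref{eq:I3}, it can be written
\[
F=\sum_{i=1}^4\frac{L_i^4}{w_i},\qquad w_1+w_2+w_3+w_4=0 .
\]
At a singular point of this quartic we may assume that $L_i^3=w_i$ for all $i$. Then $\sum L_i=\sum L_i^3=0$, which forces $L_1+L_i=0$, and hence $w_1+w_i=0$, for some $i\ne1$. So the general such form is smooth, and $\cS$ is an irreducible surface.

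Now let $w$ move along a general line in the plane $\sum w_i=0$. Where $w_1+w_2=0$, the quartic contains the line $L_1+L_2=0$. Its singular points are the three points $(L_i)=(\alpha:-\alpha:\beta:-\beta)$ with $\alpha^3=w_1$ and $\beta^3=w_3$, so it is of type \LineCubic. At each of them, the derivative of $F$ along the family is $-(\dot w_1+\dot w_2)(\alpha^{-2}-\beta^{-2})\ne0$. The three nodes thus have thickness 1, and the fibre is balanced.

Where $w_1=0$, the substitution $L_1=w_1^{1/4}z$ gives the limit $z^4+g(x,y)$. The quadratic invariant of $g$ is proportional to $w_2+w_3+w_4=0$, and its cubic invariant is not zero. So the limit is the smooth curve $y^3=x^4+1$, whose Ceresa class is torsion~\cite[Thm.~E]{LS24}, say of order $k$.

The other indices are symmetric. By Prop.~\ref{prop:criterion}, $\nu$ is locally constant along the line, hence killed by $k$. Such lines cover a dense subset of $\cS$, so $k\nu=0$ on $\cS$.
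\end{proof}

\end{document}
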